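\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\db}{\bar d}

\begin{document}

\title{Entropy production and the approach to equilibrium\\ for the Kac gas in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kac's program asks for the approach to equilibrium of a gas to be proved from an $N$ particle model, uniformly in $N$. In the Kac Walk the particles have no positions. Here they fly freely in a periodic box of side $L$ at positive density, and they undergo random collisions of finite range that conserve momentum and energy. We prove a space-time entropy production inequality for this gas, with constants independent of $N$ and $L$, assuming only that the initial law is symmetric and has entropy of order $N$. It implies that at most times up to $T$ the whole configuration is close, in Ornstein's distance, to a state that is in equilibrium on boxes of any side $1\ll\ell\ll\sqrt T$. In particular the gas becomes homogeneous and Maxwellian on the hydrodynamic time scale $L^2$. We also show that in three dimensions the entropy itself need not relax on this scale. For densities bounded by $e^{hN}$, its relaxation time lies between $cN/(\log N)^3$ and a power of $N$.
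\end{abstract}

\medskip
\leftline{\footnotesize\qquad Mathematics subject classification numbers: 82C22, 82C40, 60K35}
\leftline{\footnotesize\qquad Key Words: Kac Walk, Entropy Production, Local Equilibrium, Thermodynamic Limit}

\section{Introduction}

The Kac gas is the Markov process obtained from the Kac Walk by giving the particles positions. There are $N$ particles in the torus $\T=(\R/L\mathbb Z)^d$, where $d\ge2$ and $L\ge4$, and the density $\rho=N/L^d$ is at least some fixed $\rho_0>0$. A configuration is $\mathbf z=(z_1,\dots,z_N)$, with $z_i=(x_i,v_i)\in\T\times\R^d$. The particles move along straight lines, and the pair $(i,j)$ collides at the rate
\begin{equation}\label{rate}
k_{ij}(\mathbf z)=\frac\kappa\rho\,\one_{\{|x_i-x_j|\le1\}}\,B(|v_i-v_j|),\qquad B_0\min(1,r)\le B(r)\le B_1(1+r^2).
\end{equation}
Here $B_0,B_1>0$, and $\kappa>0$ sets the collision frequency of one particle. The choices $B(r)=r$, $B(r)=1$ and $B(r)=(1+r^2)^\gamma$ with $0\le\gamma\le1$ are all allowed. The first is the hard sphere rate. A collision takes $\mathbf z$ to the configuration $R_{ij,\sigma}\mathbf z$ in which $v_i$ and $v_j$ are replaced by
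\[
\frac{v_i+v_j}2\pm\frac{|v_i-v_j|}2\,\sigma ,
\]
with $\sigma$ drawn from the uniform probability measure $d\sigma$ on $\mathbb S^{d-1}$. Momentum and energy are conserved. The case of main interest is the thermodynamic limit, in which $L\to\infty$ with $\rho$ and $\kappa$ fixed.

Let $M_{u,\theta}$ be the Gaussian law on $\R^d$ with mean $u$ and covariance $\theta I$, $\theta\geq0$. Let $\U_Q$ be the uniform law on a set $Q$. Put $\mu=\U_\T\otimes M_{0,1}$ and $\mu_N=\mu^{\otimes N}$. The measure $\mu_N$ is invariant, and we identify a law with its density with respect to $\mu_N$. The density of the gas solves the master equation
\begin{equation}\label{master}
\partial_tF+\sum_iv_i\cdot\nabla_{x_i}F=\LL F:=\sum_{i<j}k_{ij}(\Pi_{ij}F-F),\qquad \Pi_{ij}F=\int F\circ R_{ij,\sigma}\,d\sigma .
\end{equation}
It is understood in the mild sense. On a set of bounded energy $\LL$ is a bounded operator, so there is a unique solution for each initial density.

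Kac \cite{K} proposed that equilibration be studied through the $N$ particle process, by estimates that do not deteriorate with $N$. Without positions much of this has been done. The spectral gap is bounded below \cite{J,CCL,CGL}, and Mischler and Mouhot \cite{MM} proved propagation of chaos and relaxation uniformly in $N$. In those models every particle can collide with every other. In the present one, momentum and energy have to be carried across the box. Our aim is to carry out Kac's proposal in this situation.

\subsection{The Connection with Hydrodynamics}

Processes like \eqref{master} are used to simulate gases, and in suitable limits they lead to the spatially inhomogeneous Boltzmann equation \cite{W,R}. On large scales one expects the Navier--Stokes--Fourier equations, with viscosity and thermal diffusivity of order $1/\kappa$. Hydrodynamics therefore predicts that a region of side $\ell$ comes to equilibrium in a time of order $\kappa\ell^2+\kappa^{-1}$.

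Local equilibrium for Hamiltonian systems with conservative noise was studied by Olla, Varadhan and Yau \cite{OVY}, by Fritz, Funaki and Lebowitz \cite{FFL}, and by Fritz, Liverani and Olla \cite{LO,FLO}. These works classify the translation invariant stationary states of infinite systems. They allow interaction potentials, which we do not, but they give no time scale. For the Boltzmann equation, Lions \cite{Li} obtained convergence to the Maxwellians by compactness. Desvillettes and Villani \cite{DV} obtained rates, assuming uniform bounds on the smoothness, moments and positivity of the solution. These hypotheses have since been weakened (see for instance \cite{Lee}), but such a priori bounds are not known for general data.

\subsection{Entropy Production and the Rate of Equilibration}

We write $H(\cdot|\cdot)$ for relative entropy and $H(F)=\int F\log F\,d\mu_N$. In a term indexed by $(i,j)$, $F'$ stands for $F\circ R_{ij,\sigma}$ and $\iint$ for integration against $d\sigma\,d\mu_N$. Under this measure the pair $(\mathbf z,R_{ij,\sigma}\mathbf z)$ has a symmetric law, and $k_{ij}$ takes the same value at both points. The entropy production is
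\[
D(F)=\frac12\sum_{i<j}\iint k_{ij}\,(F-F')\log\frac F{F'},
\]
and the $H$-theorem states that
\begin{equation}\label{Hthm}
H(F_t)+\int_0^tD(F_s)\,ds\le H(F_0).
\end{equation}
For data of bounded energy that are bounded above and below, this follows by differentiating along the free flow. The general case follows by approximation and lower semicontinuity.

For the original Kac Walk, Villani \cite{V} proved $D\ge\frac2{N-1}H$, and Gao, Wang and Xia \cite{GWX} have shown that this constant is optimal. Carlen, Carvalho and Einav \cite{CCE} looked instead for inequalities of the form $D/N\ge C(H/N)^{1+\epsilon}$. They obtained one with $C$ independent of $N$, under a hypothesis that they could not propagate. They obtained another for log-scalable densities, meaning $|\log F|\le CN$, with a constant that depends on $N$.

No inequality of this kind can hold for the gas, since $D$ vanishes on every product of local Maxwellians. One has to average over a time interval. It turns out that one also has to replace $H/N$ by a quantity that ignores what a vanishing fraction of the particles is doing.

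\subsection{Main Results}

\begin{definition}
For two one-particle states let $\gamma(z,z')=1$ if $x\ne x'$, and $\gamma(z,z')=\min(1,|v-v'|)$ if $x=x'$. The \emph{Ornstein distance} between two $N$ particle laws is
\[
\db(F,G)=\inf\frac1N\,\E\sum_{i=1}^N\gamma(Z_i,Z_i'),
\]
where the infimum is over all couplings of $Z\sim F$ and $Z'\sim G$.
\end{definition}

This is a version of the distance in \cite{O}. It is small when the two configurations can be coupled so that almost all the particles have exactly the same position and nearly the same velocity. It therefore controls microscopic correlations as well as macroscopic profiles. Marton's inequality \cite{Ma} gives $\db(F,\mu_N)^2\le H(F)/2N$.

\begin{definition}
Let $\ell\ge1$ with $L/\ell\in\mathbb N$, and divide $\T$ into \emph{boxes} $Q$ of side $\ell$. The set $\M_\ell$ of \emph{equilibria at scale $\ell$} consists of all mixtures of laws $f^{\otimes N}$, where $f$ is a probability measure of the form
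$f=\sum_Qp_Q\;\U_Q\otimes M_{u_Q,\theta_Q}$.
\end{definition}

Thus $\M_L$ consists of the mixtures of global equilibria. We call $F$ symmetric if it is invariant under permutations of the particles. In the next two theorems $a=1/(4(2d+1)(2d+5))$, and $C$ depends only on $d,h,\rho_0,B_0,B_1$. The first is the entropy production inequality.

\begin{theorem}\label{thm:ineq}
Let $F_0$ be symmetric with $H(F_0)\le hN$. Let $K\ge2$, $\rho\ell^d\ge K$ and $\tau\ge K\ell$. If
\[
\frac1\tau\int_0^\tau\db(F_t,\M_\ell)\,dt>\frac C{(\log K)^a},
\qquad\text{then}\qquad
\frac1\tau\int_0^\tau\frac{D(F_t)}N\,dt>\frac1{K(\kappa\tau^2+\kappa^{-1})}.
\]
\end{theorem}

Its only hypotheses on the data are propagated by the master equation. This leads to our main result.

\begin{theorem}\label{thm:main}
Let $F_0$ be symmetric with $H(F_0)\le hN$.
\begin{enumerate}[(i)]
\item If $K:=\min\{\rho\ell^d,\ T/(\kappa\ell^2+\kappa^{-1})\}\ge2$, then
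\[
\frac1T\int_0^T\db(F_t,\M_\ell)\,dt\le\frac C{(\log K)^a}.
\]
\item Consider a sequence of systems with $N\to\infty$ and $T/(\kappa L^2+\kappa^{-1})\to\infty$, in which initially $N^{-1}\sum v_i\to0$ and $N^{-1}\sum|v_i|^2\to d$ in probability. Let $\M^*$ be the set of mixtures of the laws $(\U_\T\otimes M_{0,\theta})^{\otimes N}$, $0\le\theta\le1$. Then $T^{-1}\int_0^T\db(F_t,\M^*)\,dt\to0$.
\item If in addition $T^{-1}\int_0^T\E_{F_t}|v_1|^s\,dt$ is bounded for some $s>2$, then $T^{-1}\int_0^T\db(F_t,\mu_N)\,dt\to0$.
\end{enumerate}
\end{theorem}

The time in (i) is the one that hydrodynamics predicts, at every scale $\ell$. The initial state need not be chaotic, smooth, or near a local equilibrium, and the flow may contain shocks, turbulence and vacuum. To our knowledge this is the first such bound for a gas with free flight and local conservative collisions in the thermodynamic limit.

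It is natural to ask whether $\db$ can be replaced by the entropy per particle. In three dimensions it cannot, although the entropy does relax in polynomial time. Let $\bar F_t$ be the conditional expectation of $F_t$, under $\mu_N$, given $\sum x_i\in\T$, $\sum v_i$ and $\sum|v_i|^2$. The first of these moves with constant velocity and the other two are conserved, so $\bar F_t$ is the microcanonical state attached to the data.

\begin{theorem}\label{thm:entropy}
Let $d=3$, and fix $\rho,\kappa,B$ and $h>0$. There is $c>0$ such that the following hold for all large $N$.
\begin{enumerate}[(i)]
\item There is a symmetric density $F_0\le e^{hN}$ with $H(F_t|\bar F_t)\ge hN/5$ for all $t\le cN/(\log N)^3$.
\item Every density $F_0\le e^{hN}$ satisfies $H(F_t|\bar F_t)\le1/N$ for all $t\ge N^{400}$.
\end{enumerate}
\end{theorem}

The hypothesis here is the upper half of the log-scalability of \cite{CCE}. The time in (i) is much longer than $L^2\asymp N^{2/3}$. Hence no inequality $D/N\ge cL^{-2}(H(F|\bar F)/N)^p$ holds for this class, even after averaging in time.

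We state plainly what is not proved. Theorem \ref{thm:main} concerns most times and not all times. Without the moment bound in (iii), it leaves open the possibility that $o(N)$ particles hold part of the energy on the time scale $L^2$. We prove no lower bound that matches $\kappa\ell^2$. The exponents $a$ and $400$ are not meant to be sharp.

\subsection{Organization of the Paper}

Section \ref{sec:slow} contains the main new step: a gas that produces little entropy has the same one-time laws as a process in which few particles collide. In Section \ref{sec:local} we show that free flight makes such a gas locally homogeneous, and that small entropy production then makes it locally Maxwellian. Theorems \ref{thm:ineq} and \ref{thm:main} are proved in Section \ref{sec:diff}, and Theorem \ref{thm:entropy} in Section \ref{sec:ent}.

In Sections \ref{sec:slow}--\ref{sec:diff}, the constants $C$ and $c$ depend only on $d,h,\rho_0,B_0,B_1$. Since $\db\le1$, we may assume that $K$ is large. We write $U_t$ for free flight acting on laws, and $\|\cdot\|$ for the total variation norm.

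\section{Entropy Production and Free Flight}\label{sec:slow}

We use repeatedly the entropy inequality
\begin{equation}\label{entineq}
\lambda\,\E_{\tilde P}Y\le H(\tilde P|P)+\log\E_Pe^{\lambda Y}.
\end{equation}
With $\lambda=1/4$ it shows that $H(F)\le hN$ implies
\begin{equation}\label{energy}
\E_F\sum_i|v_i|^2\le CN .
\end{equation}
Next, let $w_{ij}\ge0$ be weights that are unchanged by $R_{ij,\sigma}$ and vanish where $k_{ij}$ does. The bound $(x-y)^2\le\frac{x+y}2(x-y)\log\frac xy$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{flux}
\sum_{i<j}\iint w_{ij}|F-F'|\le\sqrt{2D(F)}\,\Big(\E_F\sum_{i<j}\frac{w_{ij}^2}{k_{ij}}\Big)^{1/2}.
\end{equation}

Near local equilibrium, most collisions are compensated by their reverses and have no effect on $F_t$. We will remove them. Using the positive part of a probability current as a jump rate goes back to Bell \cite{B}, and related comparisons between jump processes appear in stochastic thermodynamics \cite{DM}. What matters here is to keep a small fraction $\eta$ of the compensated collisions. The entropy cost is then controlled by $D$ alone, however large the collision rates are.

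For $0<\eta\le1$, let $P^\eta$ be the law on the time interval $[0,\tau]$ of the gas with rates $\eta k_{ij}$, started from $\mu_N$.

\begin{prop}\label{prop:slow}
Let $F_t$ solve \eqref{master}. There is a process $Z(t)$, made of free flights and collisions, that has law $F_t$ at each time $t\le\tau$, and whose path law $\tilde P$ satisfies
\[
H(\tilde P|P^\eta)\le H(F_0)+\frac{(1-\eta)^2}\eta\int_0^\tau D(F_t)\,dt .
\]
\end{prop}

\begin{proof}
Put $q=(1-F_t'/F_t)_+$, with $q=0$ where $F_t=0$. Start $Z$ from $F_0$, and let it jump from $\mathbf z$ to $R_{ij,\sigma}\mathbf z$ at the rate
\[
k_{ij}\,[\eta+(1-\eta)q]\,d\sigma .
\]
These rates are at most $k_{ij}$, so the process is well defined and its law stays absolutely continuous. Evaluated on $F_t$, the gain minus the loss in its forward equation is
\[
k_{ij}\big[\eta F_t'+(1-\eta)(F_t'-F_t)_+-\eta F_t-(1-\eta)(F_t-F_t')_+\big]=k_{ij}(F_t'-F_t).
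\]
So $F_t$ solves that equation. The solution is unique, because the rates are bounded on sets of bounded energy. Hence $Z(t)$ has law $F_t$.

Let $\Phi(y)=y\log y-y+1\le(y-1)^2$. Girsanov's formula for jump processes, applied for each initial configuration, gives
\begin{align*}
H(\tilde P|P^\eta)-H(F_0)&=\int_0^\tau\sum_{i<j}\iint F_t\,\eta k_{ij}\,\Phi\Big(1+\frac{1-\eta}\eta q\Big)\,dt\\
&\le\frac{(1-\eta)^2}\eta\int_0^\tau\sum_{i<j}\iint k_{ij}F_t\,q^2\,dt .
\end{align*}
Finally $F_tq^2\le(F_t-F_t')_+\log(F_t/F_t')$. By symmetry, the right side multiplied by $k_{ij}$ sums and integrates to $D(F_t)$.
\end{proof}

Call a particle \emph{fresh} until its first collision. Let $J$ be the number of collisions in $[0,\tau]$ that involve a fresh particle.

\begin{lemma}\label{lem:fresh}
Let $E\ge1$ and $\mathcal A=\{\sum|v_i|^2\le EN\}$. For all $m\geq0$,
\[
P^\eta(\{J\ge m\}\cap\mathcal A)\le\frac{(\alpha\tau)^m}{m!},\qquad\alpha=C\eta\kappa EN .
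\]
\end{lemma}

\begin{proof}
Restrict $P^\eta$ to $\mathcal A$. Take as the state the configuration together with the set $A$ of particles that are not fresh. Say that a measure on states is \emph{dominated with mass $b$} if, for each $A$, it is at most $\nu_A\otimes\mu^{\otimes A^c}$, where $\nu_A$ is supported in $\{\sum_{j\in A}|v_j|^2\le EN\}$ and $\sum_A\|\nu_A\|\le b$. The initial law is dominated with mass $1$.

Until the next collision counted by $J$, the particles in $A$ evolve as a gas on their own and the others fly freely. The requirement that no counted collision has occurred multiplies the law by a factor that is at most $1$. Since free flight preserves $\mu$, domination persists with the same mass.

By \eqref{rate}, $\int k_{ij}\,d\mu(z_i)\le C\kappa(1+|v_j|^2)/N$. So the total rate of counted collisions has integral at most $\alpha\|\nu_A\|$ against $\nu_A\otimes\mu^{\otimes A^c}$. After such a collision, the particles that are still fresh again carry the product measure, and the bound on the energy holds because we are on $\mathcal A$.

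By induction on $m\geq1$, the state just after the $m$-th counted collision, on the event that this collision occurs in $dt$, is dominated with mass $\alpha^mt^{m-1}dt/(m-1)!$. Now integrate over $[0,\tau]$.
\end{proof}

\begin{prop}\label{prop:free}
If $H(F_0)\le hN$ and $\int_0^\tau D(F_t)\,dt\le N/(K\kappa\tau)$, then
\[
\db(F_t,U_tF_0)\le\frac C{\log K}\qquad\text{for all }t\le\tau .
\]
\end{prop}

\begin{proof}
Take $\eta=\min\{1,1/(K\kappa\tau)\}$. Proposition \ref{prop:slow} gives $H(\tilde P|P^\eta)\le(h+1)N$. Take $E=e^\lambda=\sqrt K$. By Lemma \ref{lem:fresh},
\[
\log\E_{P^\eta}\exp(\lambda J\one_{\mathcal A})\le e^\lambda\alpha\tau\le CN .
\]
Then \eqref{entineq} gives $\E_{\tilde P}[J\one_{\mathcal A}]\le CN/\log K$, while \eqref{energy} gives $\tilde P(\mathcal A^c)\le C/\sqrt K$. At most $2J$ particles ever collide. For all the others, $Z(t)$ agrees with the free flight of $Z(0)$.
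\end{proof}

\begin{remark}
Free flight mixes a box of side $\ell$ in a time $\tau$ comparable to $\ell$. Proposition \ref{prop:free} applies on such an interval as soon as the entropy production per particle is small compared with $1/(\kappa\ell^2)$. This is the origin of the diffusive scale. It plays the role of the two-block estimate of \cite{GPV}.
\end{remark}

\section{Local Homogeneity and Local Thermalisation}\label{sec:local}

\begin{definition}
A law $G$ is \emph{homogeneous at scale $\ell$} if $G=\E f^{\otimes N}$ for a random probability measure $f=\sum_Qp_Q\,\U_Q\otimes\nu_Q$, where the $\nu_Q$ are probability measures on $\R^d$. We write $\varrho_Q=p_Q(L/\ell)^d$ for the relative density in $Q$.
\end{definition}

That free flight produces Poisson statistics is a classical theme \cite{D}. We need a version for arbitrarily correlated particles. We obtain it by applying the velocity averaging argument of \cite{GLPS} to conditional laws, and then coupling one particle at a time as in \cite{Ma}.

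Divide $\R^d$ into cubes $q$ of side $\beta\le1$. For a measure $g$ on $\T\times\R^d$, let $\pi g$ be the law of the position together with the cube containing the velocity. Let $\RR g$ be the measure obtained by redistributing the position uniformly in its box.

\begin{lemma}\label{lem:avg}
For every probability measure $g$ on $\T\times\R^d$ and every $A\ge2$,
\[
\frac1\tau\int_0^\tau\|\pi U_tg-\pi\RR U_tg\|\,dt\le CA\Big(\frac\ell{\beta\tau}\Big)^{1/3}+C\,\frac{1+H(g|\mu)}{\log A}.
\]
\end{lemma}

\begin{proof}
We may assume $H(g|\mu)<\infty$. Replacing $dg/d\mu$ by its minimum with $A$ removes a mass of at most $(1+H(g|\mu))/\log A$, which accounts for the last term. The remaining measure has a density $\varphi(x,v)\le AM_{0,1}(v)$ with respect to $\U_\T\otimes dv$. Put
\[
g_q(t,x)=\int_q\varphi(x-tv,v)\,dv,\qquad m_q=A\beta^d\sup_qM_{0,1}.
\]
Then $g_q\le m_q$ and $\sum_qm_q\le CA$.

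The Fourier coefficient of $g_q$ at $\xi\ne0$ is $\int_qe^{-it\xi\cdot v}\hat\varphi(\xi,v)\,dv$. Plancherel's theorem in $t$, and the Cauchy--Schwarz inequality on the sections of $q$ orthogonal to $\xi$, give
\[
\int_\R|\hat g_q(t,\xi)|^2dt\le\frac{C\beta^{d-1}}{|\xi|}\int_q|\hat\varphi(\xi,v)|^2dv .
\]
So the part of $g_q$ with frequencies $|\xi|>\omega$ has squared norm in $L^2(\U_\T)$ at most $Cm_q^2/(\beta\omega\tau)$, on average over $[0,\tau]$. By Poincar\'e's inequality in each box, the part with $|\xi|\le\omega$ is within $C\ell\omega m_q$ of its box averages in $L^2(\U_\T)$. Choose $\omega^3=1/(\beta\tau\ell^2)$ and sum over $q$.
\end{proof}

\begin{prop}\label{prop:hom}
Let $F$ be symmetric with $H(F)\le hN$, and let $\rho\ell^d\ge K$ and $\tau\ge K\ell$. There are laws $G_t=\E f_t^{\otimes N}$, homogeneous at scale $\ell$, such that
\[
\E\int|v|^2df_t\le C,\qquad\frac1\tau\int_0^\tau\db(U_tF,G_t)\,dt\le\frac C{\log K}.
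\]
\end{prop}

\begin{proof}
Set $\beta=1/\log K$ and $m=\lceil N/\log K\rceil$. Fix $t$ and let $Z\sim U_tF$. Define
\[
f=f_t=\RR\Big(\frac1m\sum_{i\le m}\delta_{Z_i}\Big).
\]
The moment bound follows from \eqref{energy} and symmetry. Let $g_k$ be the conditional law of $Z_k$ given $Z_1,\dots,Z_{k-1}$.

\emph{The coupling.} Draw $Z_1',\dots,Z_m'$ independently from $f$. For $k>m$ in turn, draw $Z_k'$ so that, conditionally on all earlier variables, $(Z_k,Z_k')$ is a coupling of $g_k$ and $f$ whose images under $\pi$ are maximally coupled. Given $Z_1,\dots,Z_m$, the $Z_k'$ are then independent with law $f$. Hence
\begin{equation}\label{coupl}
\db(U_tF,G_t)\le\frac mN+\sqrt d\,\beta+\frac1N\sum_{k>m}\E\|\pi g_k-\pi\RR g_k\|+\frac1N\sum_{k>m}\E\|\pi\RR g_k-\pi f\| .
\end{equation}

\emph{The first sum.} Free flight acts bijectively on each particle separately. So $g_k=U_tg_k^0$, where $g_k^0$ is the corresponding conditional law under $F$. The chain rule gives $\sum_k\E H(g_k^0|\mu)=H(F)\le hN$. By Lemma \ref{lem:avg} with $A=K^{1/6}$, the time average of this term is at most $C/\log K$.

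\emph{The second sum.} Here the norm equals $\sum_S|g_k(S)-f(S)|$, where $S$ runs over the sets $Q\times q$. For a set $I$ of indices, let $e_I(S)$ be the fraction of $i\in I$ with $Z_i\in S$. Then $f(S)=e_{\{1,\dots,m\}}(S)$, and by symmetry
\[
g_k(S)=\E\big[e_{\{k,\dots,N\}}(S)\,\big|\,Z_1,\dots,Z_{k-1}\big].
\]
For disjoint $I$ and $I'$, expanding the square gives
\[
\E\big(e_I(S)-e_{I'}(S)\big)^2\le\mathbb P(Z_1\in S)\big(|I|^{-1}+|I'|^{-1}\big).
\]
The sets $S$ whose cube does not meet $\{|v|\le\log K\}$ contribute at most $C/(\log K)^2$, by \eqref{energy}. The number of the other sets is
\[
n\le C(L/\ell)^d(\log K)^{2d}\le CN(\log K)^{2d}/K .
\]
By the Jensen and Cauchy--Schwarz inequalities they contribute at most $\sqrt n\,(m^{-1/2}+(N-k+1)^{-1/2})$. The average of this over $k$ is at most $C\sqrt{n/m}\le C/\log K$.
\end{proof}

We turn to the velocities. For a function $\psi(v,v_*)$, let $\Pi\psi$ be its average over the outcomes of a collision. For a probability measure $\nu$ on $\R^d$, put $\psi_{\xi,\zeta}=e^{i(\xi\cdot v+\zeta\cdot v_*)}$ and
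\[
e_\nu(\xi,\zeta)=\int(\psi_{\xi,\zeta}-\Pi\psi_{\xi,\zeta})\,d\nu^{\otimes2},\qquad
\Delta(\nu)=\int_{\R^{2d}}\frac{|e_\nu(\xi,\zeta)|\,d\xi\,d\zeta}{(1+|\xi|+|\zeta|)^{2d+2}} .
\]

\begin{prop}\label{prop:therm}
Let $F$ be a probability density, and let $G=\E f^{\otimes N}$ be homogeneous at scale $\ell$. Then
\[
\E\sum_Qp_Q\min(1,\varrho_Q)\,\Delta(\nu_Q)\le C\delta,\qquad
\delta:=\db(F,G)+(\rho\ell^d)^{-1/2}+\sqrt{\frac{D(F)}{\kappa N}} .
\]
\end{prop}

\begin{proof}
Let $\psi$ be the real or the imaginary part of $\psi_{\xi,\zeta}/(1+|\xi|+|\zeta|)$, and let $\chi=\psi-\Pi\psi$. Then $\Pi\chi=0$, $|\chi|\le2\min(1,|v-v_*|)$, and $\chi$ is $C$-Lipschitz.

Divide each box into congruent cubic \emph{cells} of side between $1/(2\sqrt d)$ and $1/\sqrt d$. Two particles in the same cell are within range of each other. Put $\omega_{ij}=1/n$ if $i\ne j$ lie in the same cell and that cell holds $n$ particles, and $\omega_{ij}=0$ otherwise. Define
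\[
X_Q=\sum_{i,j:\ x_i\in Q}\omega_{ij}\,\chi(v_i,v_j).
\]
Adding a particle to a cell, or removing one, changes the contribution of that cell by at most $C$. Also $\sum_j\omega_{ij}\le1$. So replacing $z_i$ by $z_i'$ changes $\sum_Q|X_Q|$ by at most $C\gamma(z_i,z_i')$, and
\begin{equation}\label{lip}
\E_G\sum_Q|X_Q|\le\E_F\sum_Q|X_Q|+CN\db(F,G).
\end{equation}

\emph{Upper bound under $F$.} Let $\lambda=(\rho\ell^d)^{1/2}$ and $s(x)=x/\sqrt{x^2+\lambda^2}$. Then $|x|\le xs(x)+\lambda$, $|s|\le1$ and $|s'|\le1/\lambda$. Since $\Pi\chi=0$, and $\omega_{ij}$ and $\one_Q(x_i)$ depend only on the positions,
\[
\E_F\big[\one_Q(x_i)\,\omega_{ij}\,\chi(v_i,v_j)\,s(X_Q)\big]=\iint\one_Q(x_i)\,\omega_{ij}\,\chi(v_i,v_j)\,\big[Fs(X_Q)-F's(X_Q')\big].
\]
A collision changes $X_Q$ by at most $C$, so the last bracket is at most $CF/\lambda+|F-F'|$ in absolute value. Sum over $Q$, $i$ and $j$, and apply \eqref{flux} with $w_{ij}=\omega_{ij}\min(1,|v_i-v_j|)$. We have $w_{ij}^2/k_{ij}\le C\rho\,\omega_{ij}^2/\kappa$, and $\sum\omega_{ij}^2$ is at most the number of cells, which is at most $CL^d$. There are $N/\lambda^2$ boxes. Therefore
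\begin{equation}\label{up}
\E_F\sum_Q|X_Q|\le CN/\lambda+C\sqrt{ND(F)/\kappa}.
\end{equation}

\emph{Lower bound under $G$.} Under $f^{\otimes N}$, the number $n$ of particles in a cell of $Q$ is binomial with parameters $N$ and $p$, where $Np\ge c\varrho_Q$. Given the positions, the velocities in $Q$ are independent with law $\nu_Q$. So the cell contributes $\E(n-1)_+\int\chi\,d\nu_Q^{\otimes2}$ to the mean of $X_Q$. Moreover
\[
\E(n-1)_+\ge\tfrac12Np\,\big(1-(1-p)^{N-1}\big)\ge cNp\min(1,\varrho_Q).
\]
Summing over the cells and using Jensen's inequality,
\[
\E_G\sum_Q|X_Q|\ge cN\,\E\sum_Qp_Q\min(1,\varrho_Q)\Big|\int\chi\,d\nu_Q^{\otimes2}\Big| .
\]
With \eqref{lip} and \eqref{up}, this gives
\[
\E\sum_Qp_Q\min(1,\varrho_Q)\,|e_{\nu_Q}(\xi,\zeta)|\le C(1+|\xi|+|\zeta|)\,\delta .
\]
Integrating in $\xi$ and $\zeta$ completes the proof.
\end{proof}

The last ingredient is a stable form of Maxwell's characterisation of his distribution. Its proof follows the usual stability argument for orthogonally additive functions (compare \cite{GS}). Let $W$ be the transport distance on $\R^d$ with cost $\min(1,|v-v'|)$.

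\begin{lemma}\label{lem:maxwell}
Let $E=1+\int|v|^2d\nu<\infty$. There are $u$ and $\theta\ge0$, depending measurably on $\nu$, such that
\[
W(\nu,M_{u,\theta})\le C\sqrt E\,\Delta(\nu)^{2a}.
\]
\end{lemma}

\begin{proof}
Put $\varepsilon=\sqrt E\,\Delta(\nu)^{1/(2d+1)}$. If $\varepsilon\ge1$ the claim is trivial, so assume $\varepsilon<1$. The function $e_\nu$ is bounded by $2$ and is $C\sqrt E$-Lipschitz. If $|e_\nu|=y$ at a point, then $|e_\nu|\geq y/2$ on a ball of radius $cy/\sqrt E$ around it. Integrating over this ball gives
\[
|e_\nu(\xi,\zeta)|\le C\varepsilon(1+|\xi|+|\zeta|)^2 .
\]
The function $\Pi\psi_{\xi,\zeta}$ depends on $(\xi,\zeta)$ only through $\xi+\zeta$ and $|\xi-\zeta|$. Let $\phi$ be the characteristic function of $\nu$. Compare $(\xi,\zeta)$ with $(\xi+\zeta,0)$, and $(\xi,-\xi)$ with $(\zeta,-\zeta)$. This gives
\begin{align}
|\phi(\xi+\zeta)-\phi(\xi)\phi(\zeta)|&\le C\varepsilon(1+|\xi+\zeta|^2)&&\text{if }\xi\perp\zeta,\label{orth}\\
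\big||\phi(\xi)|^2-|\phi(\zeta)|^2\big|&\le C\varepsilon(1+|\xi|^2)&&\text{if }|\xi|=|\zeta|.\label{rad}
\end{align}
Let $r=1/(2\sqrt E)$. For $|\xi|\le r$ we have $|\phi(\xi)-1|\le1/2$. On this ball the principal logarithm of $\phi$ is therefore additive on orthogonal pairs, up to an error $C\varepsilon$.

\emph{The modulus.} Let $\theta=-2r^{-2}\log|\phi(re_1)|$, so that $0\le\theta\le CE$. For $0\le s\le r^2$ put $A(s)=\log|\phi(\sqrt s\,e_1)|+\theta s/2$. By \eqref{orth} and \eqref{rad}, $A$ is additive up to $C\varepsilon$, and $A(r^2)=0$. For $s\le r^2/2$ we get $|A(s)|\le\frac12\sup|A|+C\varepsilon$. For $s\ge r^2/2$ we get $|A(s)|\le|A(r^2-s)|+C\varepsilon$. Hence $\sup|A|\le C\varepsilon$.

\emph{The phase.} The function $b=\operatorname{Im}\log\phi$ is odd. Let $|2\xi|\le r$, and take $\zeta\perp\xi$ with $|\zeta|=|\xi|$. Then $\xi+\zeta\perp\xi-\zeta$. Up to errors $C\varepsilon$, we have $b(2\xi)=b(\xi+\zeta)+b(\xi-\zeta)=2b(\xi)$. Let $u$ be the mean of $\nu$. Taylor's formula gives $|b(\xi)-u\cdot\xi|\le2E|\xi|^2$. Applying it at $2^{-n}\xi$, we find
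\[
|b(\xi)-u\cdot\xi|\le C2^n\varepsilon+2^{-n}\qquad(|\xi|\le r,\ n\ge0).
\]
A suitable $n$ makes the right side at most $C\sqrt\varepsilon$.

\emph{Conclusion.} Let $\phi_M$ be the characteristic function of $M_{u,\theta}$, and put $S(s)=\sup_{|\xi|^2\le s}|\phi-\phi_M|$. We have shown that $S(r^2)\le C\sqrt\varepsilon$. Every vector is a sum of two orthogonal vectors of equal length, so \eqref{orth} gives $S(2s)\le2S(s)+C\varepsilon(1+s)$. Iterating,
\[
|\phi(\xi)-\phi_M(\xi)|\le C\sqrt\varepsilon\,(1+E|\xi|^2)^2\qquad\text{for all }\xi .
\]
Take a $1$-Lipschitz test function bounded by $1$, and let $0<s\le1$. Cut the function off at radius $\sqrt E/s$ and convolve it with a Gaussian of width $s$. Both measures have second moment at most $CE$, so these operations cost at most $Cs$. Fourier inversion and Kantorovich duality then give
\[
W(\nu,M_{u,\theta})\le Cs+CE^{2+d/2}s^{-2d-4}\sqrt\varepsilon .
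\]
Optimising in $s$, and using $W\le1$, we obtain $W\le C(E^{2+d/2}\sqrt\varepsilon)^{1/(2d+5)}\le C\sqrt E\,\Delta(\nu)^{2a}$.
\end{proof}

\section{The Approach to Equilibrium on the Diffusive Scale}\label{sec:diff}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
We prove the contrapositive. Suppose that the time average of $D(F_t)/N$ is at most $1/(K(\kappa\tau^2+\kappa^{-1}))$. Then it is at most $1/(K\kappa\tau^2)$, so Proposition \ref{prop:free} applies. It is also at most $\kappa/K$.

Let $G_t$ be given by Proposition \ref{prop:hom} with $F=F_0$. Let $\delta_t$ be the quantity $\delta$ of Proposition \ref{prop:therm} for the pair $F_t,G_t$. By the triangle inequality,
\begin{equation}\label{deltas}
\frac1\tau\int_0^\tau\delta_t\,dt\le\frac C{\log K}.
\end{equation}

Fix $t$ with $\delta_t\le1$. Replace each $\nu_Q$ in $G_t$ by the Maxwellian $M_Q$ given by Lemma \ref{lem:maxwell}. The result lies in $\M_\ell$, and its distance from $G_t$ is at most $\E\sum_Qp_QW(\nu_Q,M_Q)$. The boxes with $\varrho_Q<y:=\sqrt{\delta_t}$ have total mass at most $y$. For the others, Lemma \ref{lem:maxwell}, the Cauchy--Schwarz inequality and the moment bound in Proposition \ref{prop:hom} give
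\[
\E\sum_{\varrho_Q\ge y}p_QW(\nu_Q,M_Q)\le C\Big(\E\sum_{\varrho_Q\ge y}p_Q\Delta(\nu_Q)^{4a}\Big)^{1/2}\le C(\delta_t/y)^{2a}.
\]
The last step uses Jensen's inequality and Proposition \ref{prop:therm}. Thus $\db(F_t,\M_\ell)\le C\delta_t^a$, and this is trivially true when $\delta_t>1$. Jensen's inequality and \eqref{deltas} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Let $K_1=K^{1/4}$. Since $T\ge K(\kappa\ell^2+\kappa^{-1})\ge2K\ell$, we can divide $[0,T]$ into intervals of a common length $\tau\in[K_1\ell,2K_1\ell]$. By \eqref{Hthm}, the intervals on which the average of $D/N$ exceeds $1/(K_1(\kappa\tau^2+\kappa^{-1}))$ have total length at most
\[
hK_1(\kappa\tau^2+\kappa^{-1})\le4hK_1^3(\kappa\ell^2+\kappa^{-1})\le4hT/K_1 .
\]
On these intervals we use $\db\le1$. At the start of each of the others the law is symmetric with entropy at most $hN$, and we apply Theorem \ref{thm:ineq} with $K_1$ in place of $K$.

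(ii) By (i) with $\ell=L$, there are sets of times, of relative measure tending to $1$, on which $\db(F_t,\M_L)\to0$ uniformly. It suffices to treat an arbitrary sequence of such times. Let $(u,\theta)$ be the random parameters of a nearly optimal mixture. For every bounded Lipschitz function $g$, the coupling and Chebyshev's inequality give
\[
\frac1N\sum_ig(v_i)-\int g\,dM_{u,\theta}\to0\qquad\text{in probability.}
\]
Take $g=\min(|v|^2,R)$ and use the conservation of energy. This shows that $(u,\theta)$ is tight, and that every limit in law satisfies $|u|^2+d\theta\le d$. Next take for $g$ a component of $v$ truncated at height $R$. The truncation errors are bounded by $1/R$ times the second moments, so the conservation of momentum gives $u=0$ in the limit. Replacing $M_{u,\theta}$ by $M_{0,\min(\theta,1)}$ therefore costs $o(1)$ in $\db$.

(iii) After discarding a further fraction $\epsilon$ of the times, we may assume that $\E_{F_t}|v_1|^s$ is bounded. The error made in truncating $|v|^2$ then tends to $0$ as $R\to\infty$, uniformly in $N$. So $\theta=1$ in the limit. Finally let $\epsilon\to0$.
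\end{proof}

\section{The Relaxation of the Entropy}\label{sec:ent}

From now on $d=3$, the constants depend on $\rho,\kappa,B,h$, and $N$ is large. The obstruction in Theorem \ref{thm:entropy}(i) is a dense clump. It contains $o(N)$ particles, so $\db$ does not see it, but its entropy is of order $N$. Its particles collide so often that it spreads very slowly.

\begin{proof}[Proof of Theorem \ref{thm:entropy}(i)]
Let $O$ be a ball of radius $1/4$ in $\T$, and put $n=\lfloor hN/\log(L^3/|O|)\rfloor\sim hN/\log N$. Let $G_0$ be $\mu_N$ conditioned on $x_1,\dots,x_n\in O$. Then $G_0\le e^{hN}$. Let $G_t$ be the corresponding solution of \eqref{master}, and let $F_t$ be its symmetrisation, which is also a solution.

Choose a smooth function $0\le\varphi\le1$, supported in the unit ball and equal to $1$ on the ball of radius $1/2$. Put $Y=\sum_{i<j\le n}\varphi(x_i-x_j)$. Initially $Y=\binom n2$. Since $\Pi_{ij}(v_i-v_j)=0$,
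\[
\frac d{dt}\E_{G_t}Y=\sum_{i<j\le n}\iint(G_t-G_t')\,\nabla\varphi(x_i-x_j)\cdot(v_i-v_j).
\]
We have $r^2/B(r)\le C(1+r^2)$. So by \eqref{flux} and \eqref{energy}, the right side is at most $C\sqrt{nN\,D(G_t)}$ in absolute value. By \eqref{Hthm},
\[
\E_{G_t}Y\ge\binom n2-CN\sqrt{nt}.
\]
For $t\le cn^3/N^2$ this is at least $\frac34\binom n2$, and so $Y\ge\frac12\binom n2$ with probability at least $1/2$. In that case the following event $\mathcal A$ occurs: some particle has at least $m=\lceil(n-1)/2\rceil$ others within distance $1$. This event is symmetric, so $F_t(\mathcal A)\ge1/2$.

Under $\bar F_t$, any $N-1$ of the positions are independent and uniform. Hence
\[
\bar F_t(\mathcal A)\le N\binom Nm\Big(\frac CN\Big)^m\le e^{-(1/2-o(1))hN}.
\]
The claim follows from $H(F_t|\bar F_t)\ge F_t(\mathcal A)\log(1/\bar F_t(\mathcal A))-\log2$.
\end{proof}

For the upper bound we need a Poincar\'e inequality for a function on straight lines that hardly depends on the direction at points of a fixed ball. Below, $d\omega$ is the uniform probability measure on $\mathbb S^2$.

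\begin{lemma}\label{lem:lines}
Let $u\ge0$ be integrable on $\T\times\mathbb S^2$, and let $S\ge1$. Put $m(s,p)=\int u(p-s\omega,\omega)\,d\omega$ and
\[
\varepsilon=\int_0^S\int_{|p|\le1/2}\int|u(p-s\omega,\omega)-m(s,p)|\,d\omega\,dp\,ds .
\]
Let $\Omega=[S/4,3S/4]\times\{|p|\le1/4\}$, and let $\bar m$ be the mean of $m$ on $\Omega$. Then
\[
\int_\Omega\int|u(p-s\omega,\omega)-\bar m|\,d\omega\,dp\,ds\le CS^5\varepsilon .
\]
\end{lemma}

\begin{proof}
The quantity $u(p-s\omega,\omega)$ is unchanged when $y=(s,p)$ is replaced by $y+t(1,\omega)$. So for each $t$, the integral of $|m(y+t(1,\omega))-m(y)|$, over those $(y,\omega)$ for which both points lie in $[0,S]\times\{|p|\le1/2\}$, is at most $2\varepsilon$.

Let $V=\sum_{l=1}^4t_l(1,\omega_l)$, with independent uniform $t_l\in[-\frac1{16},\frac1{16}]$ and $\omega_l\in\mathbb S^2$. Taking the four steps one at a time gives $\int_\Omega\E|m(y+V)-m(y)|\,dy\le8\varepsilon$. With positive probability the vectors $(1,\omega_l)$ are close to a fixed basis of $\R^4$. Given such vectors, $V$ is uniform on a non-degenerate parallelepiped centred at $0$. So the law of $V$ dominates a multiple of Lebesgue measure on a ball of some fixed radius $r_1$. Hence
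\[
\int_\Omega\int_\Omega\one_{\{|y-y'|\le r_1\}}|m(y)-m(y')|\,dy\,dy'\le C\varepsilon .
\]
The set $\Omega$ is convex. Cut the segment joining any two of its points into $n$ equal pieces, where $n\le CS$ is chosen so that the pieces have length at most $r_1$. The map from the endpoints of the segment to those of a given piece has Jacobian $n^{-4}$. So $\int_\Omega\int_\Omega|m(y)-m(y')|\le Cn^5\varepsilon$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}(ii)]
The function $\bar F_t=U_t\bar F_0$ also solves \eqref{master}, so $H(F_t|\bar F_t)$ is non-increasing. It therefore suffices to find one good time $t_0\le N^{400}$. The bound $F_t\le e^{hN}$ is preserved by the flow.

\emph{Step 1: an interval with almost no entropy production.}
Let $\tau=N^{23}$. By \eqref{Hthm}, there is an interval $[t_0,t_0+\tau]\subset[0,N^{400}]$ on which $\int D\,dt\le hN^{-376}$. Put $u=F_{t_0}$. By \eqref{flux} with $w_{ij}=k_{ij}$, and by \eqref{energy},
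\[
\int_{t_0}^{t_0+\tau}\sum_{i<j}\iint k_{ij}|F_t-F_t'|\,dt\le CN\sqrt{\tau N^{-376}}\le N^{-175}.
\]
Duhamel's formula gives $\|F_{t_0+s}-U_su\|_1\le N^{-175}$ for $s\le\tau$. On the set $A_{ij}=\{|x_i-x_j|\le1,\ |v_i-v_j|\ge N^{-6}\}$ we have $k_{ij}\ge cN^{-6}$. Consequently
\begin{equation}\label{almost}
\int_0^\tau\int_{A_{ij}}|U_su-\Pi_{ij}U_su|\,d\mu_N\,ds\le N^{-151}.
\end{equation}

\emph{Step 2: non-resonant velocities.} Let
\[
\BB=\{w:|w|<N^{-6}\}\ \cup\bigcup_{n\in\mathbb Z^3,\ 0<|n|\le N}\{w:|n\cdot w|<N^{-21}\}.
\]
A slab of width $2b$ contains a fraction at most $b/r$ of a sphere of radius $r$. It follows that $\BB$ has measure at most $CN^{-12}$ for each of the following laws:
\begin{enumerate}[(a)]
\item the uniform law on a sphere centred at $0$ of radius at least $N^{-6}$;
\item the uniform law on any sphere whose radius is bounded below independently of $N$;
\item any translate of $M_{0,1}$.
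\end{enumerate}

Let $w\notin\BB$. We claim that every line $p+sw/2$ spends a fraction at least $cL^{-3}$ of the time $s\in[\tau/4,3\tau/4]$ within distance $1/4$ of $0\in\T$. To see this, expand in Fourier series a fixed smooth bump $0\le\varphi\le1$ supported in that ball, and average along the line. The constant term is $cL^{-3}$. The coefficients are absolutely summable uniformly in $L$, so the modes with $0<|n|\le N$ contribute at most $CLN^{21}/\tau$. The remaining modes contribute at most $C(L/N)^2$. Both errors are $O(L^{-4})$.

\emph{Step 3: one pair.} Fix $i<j$. A \emph{fibre} is a set of configurations on which the other particles, $x_i+x_j$, $v_i+v_j$ and $|v_i-v_j|=2r$ are fixed. Choose $x_*$ with $2x_*=x_i+x_j$, and write $x_i=x_*+p$, $x_j=x_*-p$ and $v_i-v_j=2r\omega$. Conditionally on the fibre, $(p,\omega)$ is uniform on $\T\times\mathbb S^2$ under $\mu_N$. Free flight maps fibres to fibres, and with the base point $x_*$ carried along it acts by $p\mapsto p+sr\omega$. The operator $\Pi_{ij}$ averages over $\omega$, and the pair is within range when $|p|\le1/2$.

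On each fibre with $N^{-6}\le2r\le2N$, apply Lemma \ref{lem:lines} with $S=r\tau\in[1,N^{24}]$. Let $g_{ij}$ equal $\bar m$ on these fibres and $0$ on the others. By the claim in Step 2,
\[
\int_\T\int_{2r\omega\notin\BB}|u-\bar m|\,d\omega\,dp\le CL^3S^4\varepsilon .
\]
The integral of $\varepsilon/(rL^3)$ over the fibres is bounded by \eqref{almost}, and $CL^3S^4r\le N^{100}$. The fibres with $r>N$ carry $u$-mass at most $e^{hN-cN^2}$. So with $\Gamma_{ij}=\{v_i-v_j\notin\BB\}$ we get $\|(u-g_{ij})\one_{\Gamma_{ij}}\|_1\le N^{-50}$. Since $g_{ij}$ is constant on fibres, (a) gives $\|g_{ij}\|_1\le2$ and
\begin{equation}\label{pair}
\|u\one_{\Gamma_{ij}}-g_{ij}\|_1\le CN^{-12}.
\end{equation}

\emph{Step 4: resonant pairs are rare.} By (c), we can fix $r_0>0$ so that every translate of $\BB\cup\{|w|<r_0\}$ has $M_{0,1}$-measure at most $e^{-2h}$. Call $l\ne i,j$ a \emph{helper} if $\Gamma_{il}$ holds and $|v_i-v_l|\ge r_0$. The event that there is no helper has $u$-mass at most $e^{hN-2h(N-2)}$.

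On a fibre of the pair $(i,l)$ with $|v_i-v_l|\ge r_0$, the velocity $v_j$ is fixed and $v_i$ is uniform on a sphere of radius at least $r_0/2$. By \eqref{pair} for $(i,l)$ and by (b), the event that $l$ is a helper and $\Gamma_{ij}$ fails has $u$-mass at most $CN^{-12}$. Summing over $l$, and using \eqref{pair} again, we obtain
\begin{equation}\label{all}
\|u-g_{ij}\|_1\le CN^{-11}\qquad\text{for every pair }i<j .
\end{equation}

\emph{Step 5: all the particles.} Let $\Pi^x_{ij}$ resample $(x_i,x_j)$ uniformly given their sum. Both $\Pi^x_{ij}$ and $\Pi_{ij}$ fix $g_{ij}$. Applying $\Pi^x_{12},\Pi^x_{23},\dots,\Pi^x_{N-1,N}$ in this order gives the operator $\mathsf P^x$ that resamples all the positions given their sum. So \eqref{all} implies $\|u-\mathsf P^xu\|_1\le CN^{-10}$.

Let $\mathsf P^v$ resample all the velocities given their total momentum and energy. Carlen, Geronimo and Loss \cite[Theorem 1.1 and Section 2]{CGL} proved that, for $N\geq3$ and fixed momentum and energy, the operator $\frac2{N-1}\sum_{i<j}(I-\Pi_{ij})$ has spectral gap $\frac23\frac N{N-1}$. Therefore
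\[
\|\sqrt u-\mathsf P^v\sqrt u\|_2^2\le\frac3N\sum_{i<j}\|\sqrt u-\Pi_{ij}\sqrt u\|_2^2\le\frac3N\sum_{i<j}\|\sqrt u-\sqrt{g_{ij}}\|_2^2\le CN^{-10}.
\]
It follows that $\|u-\mathsf P^vu\|_1\le2\|u-(\mathsf P^v\sqrt u)^2\|_1\le CN^{-5}$. Since $\bar u:=\bar F_{t_0}=\mathsf P^x\mathsf P^vu$, we conclude that $\|u-\bar u\|_1\le CN^{-5}$.

Finally, $H(u|\bar u)=\int\bar u\,\Phi(u/\bar u)\,d\mu_N$, and $\Phi(y)\le|y-1|(1+\log^+y)$. On the set where $\bar u\ge e^{-N}$ we have $u/\bar u\le e^{(h+1)N}$, so this set contributes at most $CN^{-4}$. On its complement $u$ and $\bar u$ have the same mass, and the contribution is at most $\int\bar u\,(hN+\log(1/\bar u))\le CNe^{-N}$. Hence $H(u|\bar u)\le1/N$.
\end{proof}

\end{document}
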